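# Burnt pancakes: asymptotic diameter, average case and complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum number of flips needed to sort n burnt pancakes is (3/2+o(1))n. This closes the gap between 3n/2 and 2n left by Gates and Papadimitriou in 1979. For unburnt pancakes we lower the worst-case constant from 18/11 to below 3/2. In both versions, a random stack needs only (1+o(1))n flips. We also prove that sorting burnt pancakes optimally is NP-hard, that neither version has a polynomial-time approximation scheme unless P=NP, and that both have randomized (3/2+ε)-approximation algorithms.

## 1. Introduction

A *flip* reverses a top portion of a stack of pancakes of distinct sizes. In the *burnt* version it also turns each of these pancakes over, and all burnt sides must finish face down. Let f(n) and g(n) be the worst-case numbers of flips needed to sort n unburnt and n burnt pancakes, respectively.

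### Previous results

**Worst case.** Gates and Papadimitriou [10] proved 3n/2−1 ≤ g(n) ≤ 2n+3 and f(n) ≤ (5n+5)/3. The bounds on g have since improved only by additive constants, to ⌊(3n+3)/2⌋ ≤ g(n) ≤ 2n−6 for n ≥ 16 [7, 6]. Sharp results are known for the particular stack (−1,…,−n) [11, 6, 13]. The best bounds on f are 15n/14−O(1) ≤ f(n) ≤ 18n/11+O(1) [11, 5]. Hunter [12] obtained 3n/2+4 when suffix reversals are also allowed, and explained why 3/2 is a barrier for existing methods.

**Average case.** Cibulka [6] proved the upper bounds 7n/4+O(1) (burnt) and 17n/12+O(1) (unburnt). He conjectured that the burnt average is n+Θ(n/log n).

**Complexity.** Bulteau, Fertin and Rusu [4] proved that the unburnt problem is NP-hard. They left open the complexity of the burnt problem (see [14] for a tractable class). They also asked whether the approximation ratio 2 [7, 9] can be improved in either version.

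### New results

**Theorem A.** g(n) = (3/2+o(1))n.

**Theorem B.** f(n) ≤ (3/2 − 1/504 + o(1))n.

**Theorem C.** In both versions, the average number of flips needed to sort a stack of n pancakes is (1+o(1))n.

**Theorem D.** For every ε>0, both versions have a randomized algorithm that runs in expected polynomial time and always returns a sorting sequence of length at most 3/2+ε times the optimum.

**Theorem E.** Sorting burnt pancakes optimally is NP-hard. Moreover, for some δ>0 it is NP-hard to approximate the optimum within a factor 1+δ, in either version.

The main tool is a strong form of Theorem C: at most n^{(1−κ)n} stacks need more than (1+ε)n flips (Section 3). To sort a worst-case stack, we first plan how to cut it and reassemble its pieces, ignoring the restriction to prefixes. We then tie the loose ends together at random. This makes each round of the plan a typical sorting problem, to which the tool applies (Sections 4 and 5).

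We use the breakpoint graph of Bafna and Pevzner [3] and the standard contraction of sorted blocks [10, 7]. Allowing circular pieces in intermediate states is familiar from the double-cut-and-join model; see [8].

## 2. Notation

Pancakes are burnt unless stated otherwise. We regard a pancake as an edge joining its two *faces*. A *contact* of a stack A is a pair of touching faces, and C(A) is the matching formed by its n−1 contacts. Let I be the sorted stack. The edges of G=C(I) are the *target pairs*. Write d(A,B) for flip distance, and d(A)=d(A,I).

A matching F on the faces, together with the pancakes, forms paths and cycles. We call these *pieces* and *rings*, and write comp(F) for their total number. A face is *free* if F does not cover it. A matching without rings is a *layout*; then comp(F)=n−|F|.

Given stacks A and B of the same pancakes, cut A at all contacts outside C(B). Regard the resulting *segments* as single pancakes, named so that B is sorted. This gives a stack A/B, none of whose contacts is a target pair.

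**Lemma 1.**

(a) If e=|C(A)∖C(B)|, then d(A,B) ≤ d(A/B) ≤ 3(e+1).

(b) If A has at least comp(F) contacts outside a matching F, then at most 12 flips decrease the number of such contacts.

*Proof.* (a) Bring the largest unplaced segment to the top, turn it over if necessary, and flip it into place.

(b) Cutting A at its contacts outside F gives more than comp(F) segments. So some edge of F joins ends of two different segments. Move one of them next to the other to create this contact. This breaks no contact in F and creates at most three contacts. Apply (a). ∎

Thus every matching F has a *model*, meaning a stack A with fewer than comp(F) contacts outside F. For a model, |C(A)△F| ≤ 2comp(F).

We use two counting facts.

* There are at most 4ⁿ(2n)^j = e^{O(n)}n^j matchings with at most j ≤ n edges on 2n faces.
* **Omission.** In a graph of maximum degree two, omit one edge from each of some cycles and record the set of their endpoints. The omitted edges can be recovered, since each joins the two ends of a remaining path.

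## 3. Almost every stack needs about one flip per pancake

A *chain* is a sequence of K distinct contacts with named faces, (x₁,y₁),…,(x_K,y_K). Its *links* are the pairs {y_j,x_{j+1}} for j<K. The *direction* of a contact records whether y is above x.

A flip at a contact with y above x puts the old top face on x and brings y to the top. Consequently, flipping at the contacts of a chain in order creates all its links, provided each contact has y above x when its turn comes. We can arrange this cheaply for many parallel chains at once.

**Lemma 2.** Suppose a stack has K disjoint intervals and 2K+5 numbered chains with no contact in common. Suppose that, for each j, their j-th contacts lie inside the j-th interval, have the same direction, and occur in increasing or decreasing order of chain number.

Then 2K²+O(K) flips produce a stack containing all links of 2K of the chains. Every face y_j of these chains appears on top along the way. Apart from the contacts of these chains, only O(K) contacts are lost.

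*Proof.* Put k=K+2. Cut each interval at the contact of the middle chain k+1, obtaining 2K *parts*. Consider the schedule that processes the other chains in the order

1, 2k+1, 2, 2k, …, k, k+2.

It visits the parts according to a word wᵏ, where w lists each part once.

Orient every part so that y is above x in its scheduled contacts. Of the two parts of an interval, one is then used from the bottom upward; label it "(". The other is used from the top downward; label it ")". Since w has equally many labels of each kind, some cyclic rotation u of w is a balanced parenthesis word.

We execute only the factor u^{k−1} of wᵏ. It has 2K(K+1) flips and contains k−2 full copies of w, hence 2K complete chains. Call a contact *pending* if it belongs to this shortened schedule and has not yet been used.

For each matched pair of parentheses in u, form a *unit* by placing the "(" part directly above the ")" part. Stack the units from the top down in the order of their opening parentheses, with all other pancakes below. By Lemma 1, this setup takes O(K) flips and loses O(K) contacts.

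*Claim.* Let v be a balanced factor of u. Suppose the pending contacts of its units have their initial relative order and directions, and no other pending contact lies inside one of these units. Then every flip of v has y above x. Moreover, executing v preserves the order and directions of all contacts that remain pending.

We use induction, writing v=(v′)v″. Let e and e′ be the contacts used by the two displayed parentheses. They are consecutive among the pending contacts, with e above e′. The flip at e reverses the list of pending contacts above e. It moves neither e′ nor the units of v′, which lie lower. By induction, executing v′ preserves the resulting order and directions. The flip at e′ therefore reverses the same list back. Now apply induction to v″. This proves the claim.

Apply the claim k−1 times to u. Only pending contacts are cut, so the links survive once created. ∎

**Proposition 3.** For every ε>0 there is κ>0 such that the following holds for large N. Apart from at most N^{(1−κ)N} *exceptional* stacks, every stack A of N pancakes can be sorted with at most (1+ε)N flips.

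Moreover, suppose A is not exceptional, and X is a set containing exactly one face of each contact and exactly one face of each target pair. Then the sorting can be chosen so that all but εN faces of X appear on top. For fixed ε, the flips can be found in polynomial time.

*Proof.* Fix a large K. Put ζ=K⁻², q=⌊N^{1/(2K)}⌋ and M=C(A).

The multigraph M∪G consists of alternating cycles and two possibly trivial paths. By omission, at most e^{O(N)}N^{N−ζN} stacks have ζN or more cycles. Declare these exceptional.

For any other stack, divide each component into chains of K consecutive contacts, whose links are target pairs. At most K(ζN+2)=O(N/K) contacts are left over. If X is given, direct the components so that every y_j belongs to X.

For a set S of chains, obtain a matching M_S from M by replacing the contacts of each chain in S by its links and the pair {y_K,x₁}. It has N−1 edges.

*The algorithm.* Start with S empty, and maintain a stack that is a model of M_S. Divide the current stack into q consecutive *blocks* of at most ⌈N/q⌉ pancakes. Call a chain outside S *spread* if its K contacts are present and lie inside K different blocks. Stop if fewer than ζN chains are spread.

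Otherwise, at least ζN/(2q)^K spread chains have the same sequence of blocks and directions. This number tends to infinity. Repeated use of the Erdős–Szekeres monotone subsequence theorem gives 2K+5 chains satisfying Lemma 2. Apply that lemma and add the 2K completed chains to S. Use Lemma 1(b) until the stack is a model of the new M_S, and repeat.

Each application of Lemma 2 increases the number of missing edges of M_S by O(K). Each use of Lemma 1(b) decreases it. There are at most N/(2K²) iterations, so the total number of flips is at most N+O(N/K).

Suppose that on stopping, comp(M_S) ≤ ζN and at most 5ζN chains lie outside S. Then only O(N/K) contacts are not target pairs, and Lemma 1(a) finishes the sorting with O(N/K) more flips. All but O(N/K) faces of X have appeared on top. For K large this gives the required conclusion. Declare A exceptional if, for some choice of chains, the algorithm can stop in any other way.

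*Counting these stacks.* Number the faces consecutively along the components of M∪G. In this numbering, O(N) bits specify M, G, the chains and the final set S. The matching Q formed by the pancakes then determines A up to four choices. It remains to count the possible Q.

If comp(M_S)>ζN, then Q∪M_S has at least ζN−1 cycles. By omission there are at most e^{O(N)}N^{N−ζN} choices for Q.

Otherwise more than 5ζN chains lie outside S. Fewer than ζN are spread, fewer than ζN have a missing contact, and fewer than q have a contact on a block boundary. So at least 3ζN−q have two contacts inside one block.

Form a forest on the 2N faces as follows. Take the edges of M_S that are contacts inside blocks; there are at least N−ζN−q of them. For each chain just found, add one edge connecting two of its contacts in the same block. This is a forest because chains share no contacts. It can be specified with O(N) bits, and it has at most

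N−2ζN+2q ≤ N−ζN

components. Each component lies in one block, so there are at most q^{N−ζN} assignments of faces to blocks. Both faces of a pancake lie in the same block, so each assignment allows at most (2⌈N/q⌉)^N choices for Q. The total is at most

e^{O(N)} N^N q^{−ζN}.

Thus κ=ζ/(3K) works. ∎

**Proof of Theorem C.** We have N^{(1−κ)N}=o(N!), and every stack can be sorted with 3N flips. This gives the upper bound in both versions, viewing an unburnt stack as one with all burnt sides down. For the lower bound, a random stack has on average O(1) touching pairs of consecutive sizes, and a flip creates at most one. ∎

## 4. Turning plans into flips

Here "whp" means with probability tending to 1 as n→∞. All estimates are uniform when the numbers of rounds and pools, defined below, are bounded.

### 4.1 Random joints

A *pool* is a pair of disjoint sets of faces of equal size. Given a bounded number of disjoint pools, choose independently a uniformly random bijection between the two sets of each pool. Let J be the resulting matching, call its edges *joints*, and put j=|J|.

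Since m! ≥ nᵐe⁻ⁿ, the matching J is uniform on at least n^j e^{−O(n)} outcomes. This has two consequences.

**(R1)** An event with at most e^{O(n)} n^{j−n/√(log n)} outcomes has probability o(1).

**(R2)** Consider a multigraph of maximum degree two, consisting of fixed edges and the joints of specified pools. Whp only o(n) of its cycles contain a joint.

To obtain (R2), omit one joint from each such cycle and apply (R1).

### 4.2 Plans

Fix a stack A with C(A)∩G=∅. A *plan* is a sequence of layouts F₀,…,F_R contained in C(A)∪G. Each *round* F_{r−1}→F_r may delete edges of C(A) and add edges of G, subject to two conditions.

**(P1)** The graph F_{r−1}△F_r has no cycle.

**(P2)** It meets each piece of F_{r−1} in no face, in one free face, or in exactly the two faces of a deleted edge.

A round satisfying (P2) cannot create a ring: after the deletions, each remaining path receives a new edge at no more than one end.

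The times at which a face is free form an interval, its *lifetime*. Choose boundedly many pools so that the faces in each pool have the same lifetime, and all but O(1) faces with nonempty lifetime are pooled. For bounded R this is always possible, by halving each lifetime class. Let M_r consist of F_r and the joints whose faces are free at time r.

**Proposition 4.** Suppose a plan with boundedly many rounds adds D target pairs, and h faces that are not free in F₀ become free later. Then whp comp(M_r)=o(n) for every r, and any models A_r of the M_r satisfy

d(A₀,A_R) ≤ D + h/2 + o(n).

*Proof.* Each M_r has O(1) free faces, and each of its rings contains a joint. So comp(M_r)=o(n) whp by (R2). In particular, |C(A_r)△M_r|=o(n).

Since Σ_r |M_r∖M_{r−1}| ≤ D+h/2, it suffices to prove, for each r, that

d(A_{r−1},A_r) ≤ |M_r∖M_{r−1}| + o(n).  (1)

Call a joint *persistent* if its faces are free at both times r−1 and r. Let Δ be the multigraph consisting of F_{r−1}△F_r and the joints whose faces are free at exactly one of these times. It has maximum degree two and O(1) vertices of degree one. By (P1) and (R2), whp it has o(n) nontrivial components. In particular, only o(n) joints coincide with pairs added in this round. Also, the graph

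H = C(A_{r−1}) △ C(A_r)

has o(n) nontrivial components. We restrict attention to outcomes with these properties.

Let N be the number of segments of A_{r−1}/A_r. Then N ≤ |M_r∖M_{r−1}|+o(n).

*All but o(n) segments contain a persistent joint.* Discard every segment containing a face that

* is free in M_{r−1} or M_r,
* has different mates in one of these matchings and its model, or
* lies on a joint coinciding with a pair added in this round.

Only o(n) segments are discarded. Both end faces of any other segment change mates from M_{r−1} to M_r, so both are met by F_{r−1}△F_r. If the segment contained no joint of M_{r−1}, it would lie in one piece of F_{r−1}. By (P2), its ends would be joined by an edge of F_{r−1}, forming a ring. Hence it contains a joint. This joint also belongs to M_r and is not an added pair, so it is persistent.

*The stack A_{r−1}/A_r is typical.* Fix ε>0, and take κ from Proposition 3. If N<εn, then 3εn flips suffice. Suppose instead that N ≥ εn and A_{r−1}/A_r is exceptional. We encode J by the following data.

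1. Omit one persistent joint from each undiscarded segment. Record all other joints, and the set of faces of the omitted ones. There are at most n^{j−N+o(n)} possibilities. These data determine Δ.
2. Record the o(n) differences between the two matchings and their models. There are n^{o(n)} possibilities. We now know H, including which stack each of its edges belongs to.
3. Record N and the abstract stack A_{r−1}/A_r, and mark its discarded segments. For each N there are at most 2^N N^{(1−κ)N} possibilities.
4. Identify the faces of this abstract stack with actual faces. Its contacts and target pairs form a two-coloured graph isomorphic to H, apart from at most two isolated faces. The image of one face in each component determines the isomorphism. There are n^{o(n)} possibilities.

We now know the two end faces of every undiscarded segment. Walk inward from both ends, along pancakes and known edges of M_{r−1}. The two walks stop at the faces of its omitted joint. Thus the data determine J.

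The event therefore has at most n^{j−κεn+o(n)} outcomes, and has probability o(1) by (R1). Outside it, Proposition 3 bounds the distance by (1+ε)N. As ε was arbitrary, (1) follows. ∎

### 4.3 Plans made of joins

A target pair is *crossing* in a layout if its faces lie in different pieces. To *join* it, delete the edges at its faces, if any, and add the pair. A *join plan* has rounds consisting of joins of crossing pairs, with no piece used by two joins in the same round. Such rounds satisfy (P1) and (P2).

A join that deletes i edges frees i faces and changes the number of pieces by i−1. Hence h=D+comp(F_R)−comp(F₀), and Proposition 4 becomes

**d(A₀,A_R) ≤ 3D/2 + (comp(F_R)−comp(F₀))/2 + o(n).**  (2)

This is the source of the constant 3/2.

**Lemma 5.** Fix L and δ>0. Suppose F₀ has x crossing pairs, and its pieces have at most L pancakes each. For large n, there is a join plan from F₀ with O_{L,δ}(1) rounds, at least x/4 joins, and comp(F_R) ≤ δn.

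*Proof.* Colour the pieces red and blue so that at least x/2 crossing pairs have one face of each colour. Direct each red piece so that at least half of these pairs meeting it have their red face pointing forward. Keep those pairs. There are at least x/4 of them.

Give a kept pair the label (i,i′) if it is the i-th kept pair along its directed red piece and the i′-th along its blue piece. Perform one round for each label, in lexicographic order. There are at most 2L² rounds.

Each join detaches an initial fragment of what remains of a red piece and attaches it to part of a blue piece. This fragment contains no face of a kept pair still waiting to be joined. Thus a current piece with waiting faces is either a final part of one red piece, or part of one blue piece with such fragments attached. Every join is therefore crossing when performed. Pairs with equal labels come from different red pieces and different blue pieces, so the rounds are valid.

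The target pairs connect all pancakes, so every layout F has at least comp(F)−1 crossing pairs. While comp(F)>δn, repeating the construction makes at least (δn−1)/4 further joins. There are therefore O(1/δ) repetitions. Piece sizes at most double in a round, so the total number of rounds is bounded. ∎

### 4.4 Creating the first pieces

By (2), each piece of F₀ saves half a flip. The next lemma creates one piece and one prescribed contact for two flips, which again gives the rate 3/2.

An *opening* is an interval of a stack of one of the following forms:

* **Type 1:** a | b … a′ | c, read either upward or downward.
* **Type 2:** a | b … c | a′, read downward.

The letters are faces and the bars are contacts. Between the bars is a nonempty run of pancakes with the indicated end faces. The interval also includes the two pancakes immediately outside the bars.

Given s disjoint openings in a stack A, obtain F* from C(A) by deleting their 2s displayed contacts and adding their s pairs {a,a′}. In type 1 this cuts at a′|c and reverses the run. In type 2 it removes the run and closes the gap. So F* is a layout with s+1 pieces.

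**Lemma 6.** Suppose the openings all have the same type. Let J* be a random perfect matching between their faces b and their faces c, generated by boundedly many pools. Then whp comp(F*∪J*)=o(n), and every model of F*∪J* is within 2s+o(n) flips of A.

*Proof.* The component bound follows from (R2).

For type 2, flip at a|b and then at c|a′. This creates {a,a′} and moves the run to the top, with b touching the old top face and c exposed. All other pancakes keep their relative order and orientation. We may therefore process the openings in any order. Following the rings of F*∪J*, one after another, creates all but o(n) joints. Lemma 1(a) finishes the proof in this case.

For type 1, fix ε>0. If s<εn, then O(εn) flips suffice, so assume s ≥ εn. Cut A at the contacts a′|c. Regard the s+1 segments as pancakes, with A as their sorted order.

In J*, replace each face b by the face a′ of the same opening. This gives a matching on the segments with one path and o(n) rings. A ring can be merged into the path by exchanging the c-faces of an edge on the ring and an edge on the path. After o(n) exchanges we obtain a stack Π of the segments, every contact of which pairs an a′ with a c.

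The stack Π determines J* up to n^{o(n)} possibilities. By (R1), whp Π is not exceptional. Apply Proposition 3 with X the set of faces a′, and reverse the resulting sequence. It takes A to Π in at most (1+ε)(s+1) flips, and brings all but ε(s+1) faces a′ to the top.

The first time a face a′ is on top, insert one flip reversing its run a′…b. This creates {a,a′}. Continue to treat the modified segment as the same pancake. The final contacts differ from F*∪J* in O(εs)+o(n) pairs. By Lemma 1(a), the total cost is 2s+O(εs)+o(n). Since ε was arbitrary, the lemma follows. ∎

## 5. Proof of Theorem A

**Proposition 7.** Let ε be sufficiently small, with 1/ε an integer, and let n ≥ n₀(ε). Let A be a stack of n pancakes with C(A)∩G=∅. Then, for some D′ ≥ 1, at most (3/2+O(ε))D′ flips produce a stack with at least D′ target contacts. The implied constant is absolute.

*Proof.* Put L=ε⁻⁵. For each of the L possible offsets, cutting A at every L-th contact divides it into *blocks* of at most L pancakes. In each case below we construct a join plan. Its final model contains all but o(n) edges of F_R.

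**Case 1: for some offset, at least ε⁴n target pairs run between different blocks.**

Let the pieces of F₀ be these blocks. Lemma 5 gives a join plan with D ≥ ε⁴n/4 and comp(F_R) ≤ ε⁵n. By Lemma 1, d(A,A₀)=O(ε⁵n). By (2), the total cost is at most

3D/2+O(ε⁵n) = (3/2+O(ε))D.

**Case 2: C(A)∪G has at most εn cycles.**

Delete O(εn) edges from C(A) to obtain F₀ such that every piece has at most 1/ε pancakes, and every component of F₀∪G is a path with at most 1/ε target pairs. Lemma 5 gives a join plan with comp(F_R) ≤ ε²n.

The graph F_R△G is contained in F₀∪G, so it is a union of paths with at most 1/ε target pairs each. Each end of such a path is free in F_R or in G. There are thus at most comp(F_R)+1 paths, and |G∖F_R|=O(εn). Hence D ≥ (1−O(ε))n. By Lemma 1 and (2), the total cost is at most 3D/2+O(εn).

**Case 3: neither of the preceding cases holds.**

*Finding openings.* Define the length λ of a target pair to be the difference between the positions of its pancakes in A. The pair runs between blocks for exactly min(λ,L) offsets. Since Case 1 fails,

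Σ min(λ,L) < ε⁴nL = n/ε.

So fewer than εn/4 pairs have length at least ℓ=4/ε². Fix any offset. Fewer than ε⁴n pairs run between its blocks.

In each cycle of C(A)∪G, take the topmost contact a|b, with a above b. The target partner a′ of a belongs to a lower contact. These two contacts define an opening.

There are more than εn cycles. For at least εn/2 of them, the pair {a,a′} has length less than ℓ and lies inside a block. At least half of these openings have the same type. They start at distinct pancakes and contain at most ℓ+1 pancakes each. Choosing greedily from the top gives

s ≥ εn/(4(ℓ+1)) ≥ ε³n/20

disjoint openings of one type. Form F* from them, and obtain F₀ by deleting any remaining contacts between blocks. Each piece of F₀ lies inside a block, and comp(F₀) ≥ s+1.

*The plan.* Within each block, join crossing pairs that lie inside that block, one at a time, until none remains. This takes at most L joins per block. At the end, every target pair inside a block has both faces in one piece. Consequently,

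comp(F_R) ≤ ε⁴n+1.

In particular, all but O(ε⁴n) of the faces b and c of the openings get joined.

To use Lemma 6 we must pool faces b with faces c, so their lifetimes must agree. Give each block an independent uniform delay τ∈{1,…,L²}, and perform its i-th join in round τ+i. This is a join plan with at most L²+L rounds.

For L<t ≤ L², any face that gets joined does so in round t with probability 1/L². Different blocks make independent, bounded contributions. By Chebyshev's inequality, we can fix the delays so that each such round joins at least

(s−O(ε⁴n))/L² − o(n)

faces b, and at least that many faces c. For each such t, form a pool from that many faces b and equally many faces c. They all have lifetime {0,…,t−1}. These pools cover all but O(ε⁴n) of the faces b and c. Pool the other faces arbitrarily by lifetime.

*The cost.* Define J* using the joints of the special pools, together with an independent random bijection between the remaining faces b and c. The matchings M₀ and F*∪J* differ in O(ε⁴n) edges. Lemmas 6 and 1 give, whp,

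d(A,A₀) ≤ 2s+O(ε⁴n).

By (2), the total cost is at most

2s + 3D/2 − s/2 + O(ε⁴n) = (3/2+O(ε))(s+D).

Here we used ε⁴n ≤ 20εs. The final stack has at least s+D−o(n) target contacts. ∎

To sort an arbitrary stack A, replace it by A/I, apply Proposition 7, and repeat. Each application reduces the number of pancakes after contraction by at least D′. Once fewer than n₀(ε) remain, use Lemma 1. Thus

g(n) ≤ (3/2+O(ε))n + 3n₀(ε).

Together with the lower bound of [10], which is also recovered in Section 7.1, this proves Theorem A. ∎

## 6. Unburnt pancakes and approximation

An *adjacency* in an unburnt stack is a touching pair of consecutive sizes. Suppose there are α adjacencies. Contract each maximal run of adjacencies to a burnt pancake, oriented according to whether the run ascends or descends. Orient the remaining single pancakes arbitrarily. Sorting these n−α burnt pancakes sorts the original stack. Conversely, at least n−α−1 flips are necessary.

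**Proof of Theorem D.** In either version, let m be the number of burnt pancakes after contraction. The optimum is at least m−1.

For fixed accuracy, every construction above takes polynomial time. The random choices in Proposition 7 succeed with probability tending to 1. We can check the ratio of flips to target contacts and retry on failure. We therefore obtain, in expected polynomial time, a sorting with at most (3/2+ε/2)m+O_ε(1) flips.

This gives the required ratio when m exceeds a constant m₀(ε). Otherwise the optimum is at most 3m₀, and exhaustive search finds it in polynomial time. ∎

**Lemma 8.** If an unburnt stack has α adjacencies and n>84(α+2), then four flips increase the number of adjacencies by at least three.

*Proof.* Identify pancakes with their sizes. Call v *good* if v−1, v and v+1 all exist, and none of them is on top, at the bottom, or in an adjacency. A run of k ≥ 2 pancakes spoils at most k+2 ≤ 4(k−1) sizes. So at most 4α+8 sizes are not good.

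Write v→w if w initially touches v−1 or v+1. Each w has at most four predecessors. Since n>(1+4+16)(4α+8), there is a good v from which every size reachable in one or two steps is good.

Let t be the top pancake and p the pancake below v. By symmetry of the sizes, assume p<v, and put u=v−1. Then u∉{t,p}.

1. Flip v to the top. This makes t touch p.
2. Flip v onto u. The new top pancake w initially touched u, so w is good.
3. Choose z∈{w−1,w+1} outside {u,v,p}. This is possible because neither candidate is u, and {w−1,w+1}={p,v} would force w=u. Also z≠t, so z still has its initial neighbours. Flip w onto z. The new top pancake y satisfies w→y, so y is good.
4. Choose x∈{y−1,y+1} outside {u,v}, and flip y onto x.

We have x≠z, since y and z initially touched and did not form an adjacency. The last flip cuts just above x, so it preserves both {u,v} and {w,z}; in the latter pair, w lies above z. No initial adjacency is cut. The three new adjacencies are {u,v}, {w,z} and {x,y}. ∎

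**Proof of Theorem B.** Apply Lemma 8 until α ≥ n/84−2. Then contract and use Theorem A. The total number of flips is at most

4α/3 + 3(n−α)/2 + o(n) ≤ 3n/2 − n/504 + o(n). ∎

## 7. Hardness

### 7.1 A lower bound from timing

Let C(A)∩G=∅, and fix a sequence of T flips sorting A. Give a target pair the time 2t−1 if flip t first creates it. Give an original contact the time 2t if flip t first cuts it. These times are all distinct.

A face is *broken* if it has both an original contact and a target pair, and their times do not differ by 1. An original contact and a target pair are *tied* if they are disjoint and together use the four faces of two pancakes.

**Lemma 9.**

(a) If β faces are broken, then T ≥ n−1+β/2.

(b) The times along an alternating path with no broken inner face form an interval of integers.

(c) An original contact has an earlier time than a target pair tied to it.

*Proof.* (a) Exactly n−1 flips create a target pair for the first time. Call the others *wasted*. Suppose flip t first cuts the contact of a broken face z. If z is below the spatula, flip t creates a contact at z. It must be wasted, since otherwise the two times at z differ by 1. If z is above the spatula, it becomes the top face, and flip t+1 must be wasted for the same reason. Each wasted flip is charged at most twice: by the face below the spatula and by the previous top face.

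(b) The times are distinct, and successive times differ by 1.

(c) The two pairs cannot be present together, since they would form a ring. Nor can one flip cut the first and create the second, because the pairs cut and created by a flip share a face. ∎

Call two edge-disjoint alternating paths *coupled* if each contains a contact tied to a target pair of the other. By (b) and (c):

**(∗) Of two coupled paths, at least one has a broken inner face.**

For example, in (−1,…,−n), the two-edge paths centred at the two faces of any inner pancake are coupled. This gives d(A) ≥ 3n/2−2, recovering the lower bound of [10] up to a constant.

Write i⁻ and i⁺ for the upper and lower faces of pancake i in I. A *separator* consists of four pancakes that read (1,2,3,4) in I, after shifting their names, and read (1,−2,−3,4) or its reversal in A. Its three inner contacts and three inner target pairs form an alternating cycle.

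**Lemma 10.** At least two faces of this cycle are broken.

*Proof.* Otherwise its six edges have consecutive times. The earliest is a contact, because a target pair cannot be created while both its faces still have their original contacts. So one flip cuts the intact separator, and the next three create its target pairs.

The separator is symmetric under reversal and renaming, so assume it reads (1,−2,−3,4) downward just before the first of these flips. A flip can create a target pair only if the partner of the top face points upward.

* Cutting below 1 exposes 1⁺, but 2⁻ points downward.
* Cutting below −3 exposes 3⁻, but then 2⁺ points downward.
* Cutting below −2 gives (2,−1,…). The next flip must give (−2,−1,…). Now 2⁺ is exposed, but 3⁻ points downward.

Each case is a contradiction. ∎

### 7.2 The reduction

We use the following known result. For some δ₀>0, it is NP-hard to approximate the vertex cover number of a cubic graph within a factor 1+δ₀ [1, 2]. Let Γ be a cubic graph with m vertices and vertex cover number τ. Note that τ ≥ m/2.

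We first construct the alternating cycles of contacts and target pairs, and then decide which faces form pancakes.

A *gate* is an alternating path with 40 edges on each side of a central face. Its *early* side starts from the centre with a contact, and its *late* side starts with a target pair. Reserve the 11th, 21st and 31st edges on each side. These are three early contacts and three late target pairs.

For each vertex v of Γ, make two cycles by concatenating new gates in the cyclic orders

* Z_v: P₁, S_v, H′₁, H′₂, reversed P₂;
* Z′_v: P′₁, reversed P′₂, H₁, H₂.

A gate is traversed early side first unless it is marked as reversed. Insert one edge between consecutive gates where needed to maintain alternation. Call all edges of these cycles *core edges*, and let D be the number of core target pairs.

For each v and i=1,2, couple P_i with H_i, and P′_i with H′_i. For each edge uv of Γ, couple S_u with S_v. To couple two gates, tie an unused reserved contact of each to an unused reserved target pair of the other. Each tie is made by introducing two *short* pancakes, which match the faces of the contact to those of the target pair.

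Pair the remaining faces into *long* pancakes as follows. At present the pancakes form only paths with the contacts, and only paths with the target pairs. While at least four faces lack pancakes, choose one. Pair it with another that is not the opposite end of its path in either graph; at most two choices are forbidden. When two faces remain, give each its own long pancake with a new outer face. Both graphs are now single paths, and so define an initial stack and a sorted stack.

Finally, replace each of the s long pancakes by a separator, whose two outer faces take the roles of the old faces. Call the resulting initial stack A. The construction is deterministic and takes polynomial time. It has n=Θ(m) pancakes, no contact is a target pair, and n−1=D+3s.

**Proposition 11.** d(A) = D+4s+2m+τ/2+o(m).

*Proof. Lower bound.* The graph of prescribed couplings is Γ together with 4m disjoint edges. By (∗), the gates contain at least τ+4m broken inner faces. The separators contain another 2s by Lemma 10. Apply Lemma 9(a).

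*Upper bound.* Call a separator *open* if its inner edges are {1⁺,2⁻} and {3⁻,4⁻}, with 2⁺ and 3⁺ free. It is then split into two halves. This state is produced from A by the type 1 opening

1⁺ | 2⁺ … 2⁻ | 3⁺,

and from I by the type 1 opening

4⁻ | 3⁺ … 3⁻ | 2⁺.

Let F₀ consist of the core contacts and the open separators. Let F₆ consist of the core target pairs and the open separators. Use one pool pairing all faces 2⁺ with all faces 3⁺, and leave the two outer faces of the stack unpooled. By Lemma 6, whp

d(A,A₀)+d(A₆,I) ≤ 4s+o(n).

Fix a minimum vertex cover. We construct a plan from F₀ to F₆ by splitting the core cycles into arcs at gate centres. Processing an arc means deleting its contacts and adding its target pairs.

* Split Z_v at the centres of P₁ and P₂. Process the arc containing their early sides in round 1.
* If v is outside the cover, process the other arc of Z_v in round 4. If v is in the cover, split that arc at the centre of S_v. Process the part containing the early side of S_v in round 3, and the other part in round 5.
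* Split Z′_v at the centres of P′₁ and P′₂. Process the arc containing their early sides in round 2, and the other arc in round 6.

At every splitting face, the contact is deleted before the target pair is added. So all intermediate states are matchings, and exactly h=4m+τ faces become free. Condition (P1) holds because no cycle is processed in a single round.

In each tie, the contact is processed in an earlier round than the target pair. For P_i and H_i, the helper H_i is processed in round 2, between the two sides of P_i. For P′_i and H′_i, the helper is processed in round 4 or 5, between rounds 2 and 6. For S_u and S_v, it follows because at least one of u and v is in the cover.

It remains to check (P2). Since all separators are open, a piece without short pancakes is either one separator half, or two halves joined by a core edge. Such a piece satisfies (P2).

Consider the two short pancakes tying a contact e to a target pair e′. Initially their piece contains three core edges: e and the two contacts next to e′ on its cycle. In the round of e, this piece is met only at the faces of e. The two short pancakes then lie in different pieces, each containing one of the contacts next to e′. In the round of e′, each of these pieces is met only at that contact. No other round meets them. This proves (P2).

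Proposition 4 now gives d(A₀,A₆) ≤ D+(4m+τ)/2+o(n), as required. ∎

**Proof of Theorem E.** The numbers D, s and m are known, d(A)=O(m), and τ ≥ m/2. By Proposition 11, a (1+δ)-approximation to d(A) gives a (1+O(δ)+o(1))-approximation to τ. For sufficiently small δ this is NP-hard.

For the unburnt version, replace each of the n burnt pancakes by a run of 3n+2 consecutive sizes, ascending or descending according to its orientation. The new stack needs at most d(A) ≤ 3n flips. An optimal sequence therefore leaves some contact inside each run uncut. Keep only the two pancakes at one such contact in each run, and regard them as one burnt pancake. The sequence then induces a sorting of A with no more flips. The two optima are equal, so the hardness transfers. ∎

## 8. What remains open

We have not determined the asymptotic constant for f(n), and have not optimized the saving 1/504. Our error terms are too weak to decide whether g(n)=3n/2+O(1), or to prove the second-order term in Cibulka's conjecture. The best achievable approximation ratio also remains open.

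## References

1. P. Alimonti and V. Kann, Some APX-completeness results for cubic graphs, *Theoret. Comput. Sci.* 237 (2000).
2. S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy, Proof verification and the hardness of approximation problems, *J. ACM* 45 (1998).
3. V. Bafna and P. Pevzner, Genome rearrangements and sorting by reversals, *SIAM J. Comput.* 25 (1996).
4. L. Bulteau, G. Fertin and I. Rusu, Pancake flipping is hard, arXiv:1111.0434.
5. B. Chitturi, W. Fahle, Z. Meng, L. Morales, C. O. Shields, I. H. Sudborough and W. Voit, An (18/11)n upper bound for sorting by prefix reversals, *Theoret. Comput. Sci.* 410 (2009).
6. J. Cibulka, On average and highest number of flips in pancake sorting, *Theoret. Comput. Sci.* 412 (2011); arXiv:0901.3119.
7. D. S. Cohen and M. Blum, On the problem of sorting burnt pancakes, *Discrete Appl. Math.* 61 (1995).
8. G. Fertin, G. Jean and A. Labarre, Sorting genomes by prefix double-cut-and-joins, arXiv:2208.14315.
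9. J. Fischer and S. W. Ginzinger, A 2-approximation algorithm for sorting by prefix reversals, *Proc. ESA* (2005).
10. W. H. Gates and C. H. Papadimitriou, Bounds for sorting by prefix reversal, *Discrete Math.* 27 (1979).
11. M. H. Heydari and I. H. Sudborough, On the diameter of the pancake network, *J. Algorithms* 25 (1997).
12. Z. Hunter, A new upper bound to (a variant of) the pancake problem, arXiv:2211.14678.
13. G. Jäger and N. Oijid, Exact number of flips required to sort a burnt stack of pancakes, *Proc. Symposium on Combinatorial Search* 19, doi:10.1609/socs.v19i1.43076.
14. A. Labarre and J. Cibulka, Polynomial-time sortable stacks of burnt pancakes, arXiv:1010.0219.
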